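\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{L\"uck approximation in characteristic $p$ for almost all\\ $p$-adic analytic towers of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
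\maketitle

\begin{abstract}
Let $F$ be a free group of finite rank, let $G$ be a uniform pro-$p$ group with non-soluble Lie algebra, and let $k$ be a field of characteristic $p$. We prove the L\"uck approximation conjecture over $k$ for the towers defined by almost every homomorphism $F\to G$. For these homomorphisms, $k[F]$ generates Cohn's free field inside the skew field of the Iwasawa algebra $k[[G]]$. The proof rests on a finiteness theorem valid for arbitrary groups: in a one-parameter analytic family of $p$-adic representations, the limiting rank of a matrix over the group algebra is constant outside a finite set. As further applications we obtain sublinear growth of mod $p$ homology in towers of knot exteriors, and of $p$-ranks of class groups in $PGL_2$-extensions of number fields.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notations}
Throughout, $p$ is a prime and $k$ is a field of characteristic $p$. We put $q=p$ for odd $p$ and $q=4$ for $p=2$. The letter $\cO$ stands for the ring of integers of a finite extension of $\Qp$, with maximal ideal $\fm=\varpi\cO$.

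For a profinite group $H$ we write $k[[H]]=\varprojlim k[H/W]$, where $W$ runs over the open normal subgroups. A matrix $A$ over $k[[H]]$ acts by left multiplication on columns with entries in $k[H/W]$. We denote by $\rk_{H/W}(A)$ the rank of this $k$-linear map divided by $[H:W]$. When $H$ is virtually pro-$p$, these numbers have a limit $\rk_H(A)$ as $W$ shrinks (section \ref{S2}).

Let $\rho:\Gamma\to H$ be a homomorphism to such a group, and let $A$ be a matrix over $k[\Gamma]$. We put $\rk_\rho(A)=\rk_H(\rho(A))$. For any descending chain $(H_n)$ of open normal subgroups of $H$ with trivial intersection we then have
$$
\rk_\rho(A)=\lim_{n\to\infty}\rk_{\Gamma/\Gamma_n}(A)\ ,\qquad \Gamma_n=\rho^{-1}(H_n)\ .
$$
The chain $(\Gamma_n)$ is called a $p$-adic analytic tower when $H$ is a $p$-adic Lie group.

If $\Gamma$ is residually torsion-free nilpotent, it is orderable, and $k[\Gamma]$ generates a skew field $\mathcal D_{k\Gamma}$ in the ring of Malcev--Neumann series. This skew field is independent of the order (\cite{BLLS} \S4). We denote by $\rk_{\mathcal D}(A)$ the rank of $A$ over it. For a free group $F$, Lewin \cite{Le} showed that $\mathcal D_{kF}$ is the free field, that is, the universal field of fractions of $k[F]$.

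\subsection{General overview}
The L\"uck approximation conjecture concerns a descending chain $(\Gamma_n)$ of normal subgroups of finite index in $\Gamma$ with trivial intersection. It asserts that $\rk_{\Gamma/\Gamma_n}(A)$ converges to a limit which is independent of the chain (see \cite{J1}). In characteristic zero this is a theorem of L\"uck \cite{Lu} over $\mathbb Q$, and of Jaikin-Zapirain \cite{J2} in general. For a residually torsion-free nilpotent group in characteristic $p$ the predicted limit is $\rk_{\mathcal D}(A)$; compare \cite{BLLS} \S4 and the conjecture in the introduction of \cite{FHL}.

\begin{definition}
Let $\Gamma$ be residually torsion-free nilpotent. A homomorphism $\rho$ from $\Gamma$ to a virtually pro-$p$ group is called approximating if $\rk_\rho(A)=\rk_{\mathcal D}(A)$ for every field $k$ of characteristic $p$ and every matrix $A$ over $k[\Gamma]$.
\end{definition}

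Taking $A=\gamma-1$ shows that an approximating homomorphism is injective.

In characteristic $p$, approximation theorems are available for amenable groups (see \cite{LLS}, \cite{J1}), for chains built from torsion-free nilpotent quotients (\cite{BLLS} \S4), and for chains induced from a free-by-$\Zp$ pro-$p$ group \cite{JS}. For Betti numbers they are also available for right-angled Artin groups and related groups \cite{FHL}. In a $p$-adic analytic tower, the work of Harris \cite{Ha}, Calegari--Emerton \cite{CE} and Bergeron--Linnell--L\"uck--Sauer \cite{BLLS} shows that the limit exists and is a rank over the Iwasawa algebra. It leaves open the problem of identifying this rank with $\rk_{\mathcal D}$. To our knowledge, no approximating homomorphism from a non-abelian free group to a compact $p$-adic Lie group was known.

We show that almost every homomorphism from a free group of finite rank to a uniform group with non-soluble Lie algebra is approximating. The argument has three steps.

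1. \ Let $\rho$ depend analytically on a parameter. The rank attached to the whole family is already attained on a jet of finite order, at any given point.

2. \ One member of the family at distance $p^{-r}$ from that point has at least the rank of the jet, once $r$ is large. Indeed, the layer of order $j$ of the jet appears in the graded Iwasawa algebra through $p^{jr}$-th powers, and different layers cannot cancel.

3. \ A homomorphism from a free group to a uniform group is joined to the trivial one by an analytic line. At the trivial homomorphism the jets have torsion-free nilpotent images, for which the limit of the ranks is known.

Step 2 is a non-commutative form of Kronecker's substitution. The use of high $p$-th powers to separate variables also occurs in Chai's rigidity theorem \cite{Ch} and in Ardakov's work on prime ideals \cite{Ar}. The input for step 3 is a theorem of Jaikin-Zapirain \cite{J3}.

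\subsection{Ranks in a family}
A family of representations of $\Gamma$ is a homomorphism $\rho:\Gamma\to GL_N(\cO[[T]])$. Its members are the homomorphisms $\rho_a:\Gamma\to GL_N(\cO)$ obtained by putting $T=a$, for $a\in\fm$.

\begin{theorem}\label{A}
Let $\Gamma$ be any group, let $\rho$ be a family of representations of $\Gamma$, and let $A$ be a matrix over $k[\Gamma]$. Then $\rk_{\rho_a}(A)\le\rk_\rho(A)$ for all $a\in\fm$, with equality for all but finitely many $a$.

The same holds when $\Gamma$ is profinite, $\rho$ is continuous and $A$ has entries in $k[[\Gamma]]$.
\end{theorem}

The closest earlier results known to us are those of Greenberg \cite{Gr}, Baba\u{\i}cev \cite{Bab} and Monsky \cite{Mo} on the $\mu$-invariant as a function on the set of $\Zp$-extensions of a number field. There all the towers are quotients of one $\Zp^d$-tower. In Theorem \ref{A} the closure of $\rho(\Gamma)$ is in general neither commutative nor of finite rank.

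\subsection{Main theorem}

\begin{theorem}\label{B}
Let $F$ be a free group of finite rank $d$, and let $G$ be a uniform pro-$p$ group whose Lie algebra is not soluble. Identify $\operatorname{Hom}(F,G)$ with $G^d$.

(i) For a matrix $A$ over $k[F]$, the set of $\phi\in G^d$ with $\rk_\phi(A)\ne\rk_{\mathcal D}(A)$ is closed and has Haar measure zero.

(ii) Outside a meagre set of Haar measure zero, every $\phi\in G^d$ is approximating. For such $\phi$, the skew field generated by $\phi(k[F])$ in the skew field of fractions of $k[[G]]$ is the free field $\mathcal D_{kF}$.
\end{theorem}

For example, $G$ may be the kernel of $SL_n(\Zp)\to SL_n(\mathbb Z/q\mathbb Z)$ with $n\ge2$.

The theorem does not prove the conjecture for every tower. The method does not locate the exceptional set, so it does not decide the case of a prescribed embedding, such as that of a congruence subgroup of $SL_2(\mathbb Z)$. Also, step 3 does not apply to a general compact $p$-adic Lie group.

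\subsection{Structure of the paper}
Section \ref{S2} collects the properties of $\rk_H$. Section \ref{S3} contains the substitution argument. In section \ref{S4} we prove Theorem \ref{A} and compute the generic rank of a faithful family which passes through the trivial representation. Section \ref{S5} proves Theorem \ref{B} and gives approximating representations of surface groups. Section \ref{S6} applies Theorem \ref{A} to Betti numbers and to class groups.

\section{The rank function of a virtually pro-$p$ group}\label{S2}

{\sl In this section all profinite groups are virtually pro-$p$ and all homomorphisms are continuous.} The results are standard (see \cite{BLLS} \S2 and \S4). We give the short proofs in the generality which we need.

\subsection{Monotonicity}
Let $H$ be finite and let $V$ be a normal $p$-subgroup. The cokernel $M$ of a matrix $A$ over $k[H]$ is a right $k[H]$-module, and its module of coinvariants $M_V$ is the cokernel of $A$ over $k[H/V]$. As $k[V]$ is local, Nakayama's lemma gives $\dim_kM\le|V|\dim_kM_V$. Hence $\rk_{H/V}(A)\le\rk_H(A)$.

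For a profinite $H$ it follows that $\rk_{H/W}(A)$ increases as $W$ decreases through open normal pro-$p$ subgroups. So the limit $\rk_H(A)$ exists and is the supremum over these $W$.

\begin{lemma}\label{mono}
Let $A$ be a matrix over $k[[H]]$.

(i) If $f:H\to H'$ has pro-$p$ kernel, then $\rk_{H'}(f(A))\le\rk_H(A)$. Equality holds when $f$ is injective.

(ii) If the homomorphisms $f_m:H\to H_m$ have decreasing pro-$p$ kernels with trivial intersection, then $\rk_H(A)=\sup_m\rk_{H_m}(f_m(A))$.

(iii) Let $H_0$ be an open normal subgroup with coset representatives $h_i$. Let $A^\flat$ be the matrix over $k[[H_0]]$ of left multiplication by $A$, for the decomposition $k[[H]]=\bigoplus_ih_ik[[H_0]]$. Then $\rk_{H_0}(A^\flat)=[H:H_0]\rk_H(A)$.
\end{lemma}

\begin{proof}
(i) Let $W'$ be an open normal pro-$p$ subgroup of $H'$. Then $W=f^{-1}(W')$ is an open normal pro-$p$ subgroup of $H$. The ring $k[H'/W']$ is a free module over its subring $k[H/W]$, so $\rk_{H'/W'}(f(A))=\rk_{H/W}(A)$. This gives the inequality. If $f$ is injective, the subgroups $W$ so obtained are cofinal, by compactness.

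(ii) By compactness every open subgroup of $H$ contains some $\ker f_m$. It then contains $f_m^{-1}(W')$ for some open normal pro-$p$ subgroup $W'$ of $H_m$, and we conclude as in (i).

(iii) For $W\subset H_0$ open and normal in $H$, the matrices $A$ and $A^\flat$ define the same $k$-linear map at level $W$.
\end{proof}

\subsection{Uniform groups}\label{unif}
Let $U$ be a uniform pro-$p$ group, let $I$ be the augmentation ideal of $R=k[[U]]$, and put $V=U/U^p$. Choose $g_1,\dots,g_n\in U$ lifting a basis of $V$, and put $y_i=g_i-1$. We recall Lazard's results (\cite{DDMS} Chapter 7; the case of a general $k$ follows by extending scalars in each $\Fp[[U]]/I^j$).

Every element of $R$ is uniquely a series $\sum_\alpha\lambda_\alpha y^\alpha$ in the ordered monomials $y^\alpha=y_1^{\alpha_1}\cdots y_n^{\alpha_n}$, with $\lambda_\alpha\in k$. The graded ring of the $I$-adic filtration is the polynomial ring $k\otimes_{\Fp}\Sym V$. For $g\in U$, the class of $g-1$ in $I/I^2$ is the class of $g$ in $V$.

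Consequently the $I$-adic order $v$ satisfies $v(xy)=v(x)+v(y)$, and $R$ is a noetherian domain. We write $Q(U)$ for its skew field of fractions. Since $g^{p^j}-1=(g-1)^{p^j}$, we have
\begin{equation}\label{ker}
\ker\big(R\to k[U/U^{p^j}]\big)\ \subset\ I^{p^j}\ .
\end{equation}

\begin{lemma}[Harris]\label{harris}
For a matrix $A$ over $R$, the number $\rk_U(A)$ is the rank of $A$ over $Q(U)$. In particular it is an integer.
\end{lemma}

\begin{proof}
a) Let $z\in R$ be non-zero, with symbol $\bar z\in k[X_1,\dots,X_n]$. The cokernel of $z$ on $k[U/U^{p^j}]$ has dimension at most that of $k[X_1,\dots,X_n]/(X_1^{p^j},\dots,X_n^{p^j},\bar z)$. This ring is spanned by the monomials with exponents $<p^j$ which are not divisible by the lexicographically leading monomial of $\bar z$. There are at most $v(z)p^{j(n-1)}$ of them. Hence $\rk_U(z)=1$.

b) If a square matrix $P$ over $R$ is invertible over $Q(U)$, then $P'P=z\cdot 1$ for some matrix $P'$ over $R$ and some $z\neq0$. By a), the normalized corank of $P$ tends to $0$. Therefore multiplying a matrix by $P$ on either side does not change its $\rk_U$. By Gaussian elimination and clearing of denominators, there are two such matrices for which $P_1AP_2$ is diagonal. We apply a) to the non-zero diagonal entries.
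\end{proof}

\section{Substitution of a small parameter}\label{S3}

{\sl We fix $N\ge1$ and put
$$
U=1+qM_N(\cO)\ ,\quad U_m=1+qM_N(\cO[\varepsilon]/\varepsilon^m)\ ,\quad U_\infty=1+qM_N(\cO[[\varepsilon]])=\varprojlim_m U_m\ .
$$
The letters $I$, $v$ and $V$ refer to the group $U$.}

\bigskip
For a $\Zp$-algebra $C$ which is free of finite rank, the group $1+qC=\exp(qC)$ is uniform, and its subgroup of $p^j$-th powers is $1+qp^jC$. So $U$ and $U_m$ are uniform. We identify $V$ with $M_N(\cO)/pM_N(\cO)$ by $1+qx\mapsto x$. The logarithm and exponential series show that, for $x\in M_N(\cO)$ and $j\ge0$,
\begin{equation}\label{root}
1+qp^jx=h^{p^j}\quad\text{with } h\in U\ ,\quad h\equiv1+qx \pmod{pq}\ .
\end{equation}

\subsection{Separation of the layers}

\begin{lemma}\label{digits}
For $0\le j<m$, let $\ell_j=(\ell_{j,1},\dots,\ell_{j,n})$ be a basis of $V$ and let $0\le\nu_j<p^r$ be an integer. Then the polynomials
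$$
\prod_{j=0}^{m-1}\big(\ell_j^{\alpha_j}\big)^{p^{jr}}\ ,\qquad \alpha_j\in\mathbb N^n,\quad |\alpha_j|=\nu_j\ ,
$$
are linearly independent in $k\otimes_{\Fp}\Sym V$.
\end{lemma}

\begin{proof}
They are the images of the elements of a basis under the $\Fp$-linear map
$$
\bigotimes_{j}\Sym^{\nu_j}V\to\Sym V\ ,\qquad \otimes_jf_j\mapsto\prod_jf_j^{p^{jr}}\ .
$$
It suffices to see that this map is injective, and for that we may use the same basis $X=(X_1,\dots,X_n)$ in all the factors. Then $\otimes_jX^{\alpha_j}$ is sent to the monomial with exponent $\sum_jp^{jr}\alpha_j$. The entries of the $\alpha_j$ are $<p^r$, so they are recovered from this exponent as digits in base $p^r$.
\end{proof}

Let $r\ge1$ and $b\in p^r\cO^\times$. Since $b^m\in p^{mr}\cO$, the substitution $\varepsilon\mapsto b$ defines a homomorphism $U_m\to U/U^{p^{mr}}$. By \eqref{ker} it induces a continuous homomorphism of $k$-algebras
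$$
\pi_b:\ k[[U_m]]\ \to\ k[[U]]/I^{p^{mr}}\ .
$$

\begin{proposition}\label{kron}
Let $z\in k[[U_m]]$ be non-zero. There is an integer $r_0\ge1$ such that $\pi_b(z)\ne0$ for all $r\ge r_0$ and all $b\in p^r\cO^\times$.
\end{proposition}

\begin{proof}
a) Let $e_1,\dots,e_n$ be a $\Zp$-basis of $M_N(\cO)$. The elements $g_{j,i}=1+q\varepsilon^je_i$, for $0\le j<m$ and $1\le i\le n$, lift a basis of $U_m/U_m^p$. Put $y_{j,i}=g_{j,i}-1\in k[[U_m]]$ and expand
$$
z=\sum_\alpha\lambda_\alpha y^\alpha\ ,\qquad\alpha=(\alpha_0,\dots,\alpha_{m-1})\in(\mathbb N^n)^m\ .
$$
We call $(|\alpha_0|,\dots,|\alpha_{m-1}|)\in\mathbb N^m$ the type of $\alpha$. We compare two types at the largest index where they differ; this is a well-ordering. Let $\nu$ be the least type of an $\alpha$ with $\lambda_\alpha\ne0$, and put $S=\sum_j\nu_j$. We choose $r_0\geq 1$ with $p^{r_0}>S$.

b) Let $b=p^ru$ with $r\ge r_0$ and $u\in\cO^\times$. The substitution sends $g_{j,i}$ to the class of $1+qp^{jr}u^je_i$. By \eqref{root} this matrix is $h_{j,i}^{p^{jr}}$, where $h_{j,i}$ has class $\ell_{j,i}=u^je_i$ in $V$. For each $j$ these classes form a basis of $V$, because $u$ is a unit. As
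$$
\pi_b(y_{j,i})=(h_{j,i}-1)^{p^{jr}}\ ,
$$
the element $\pi_b(y^\alpha)$, for $\alpha$ of type $\mu$, is represented by an element of $k[[U]]$ with order and symbol
$$
w(\mu)=\sum_j\mu_jp^{jr}\qquad\text{and}\qquad\prod_j\big(\ell_j^{\alpha_j}\big)^{p^{jr}}\ .
$$

c) Let $\mu>\nu$, and let $j$ be the largest index where they differ. Then
$$
w(\mu)-w(\nu)\ \ge\ p^{jr}-\sum_{i<j}\nu_ip^{ir}\ \ge\ p^{jr}-Sp^{(j-1)r}\ >\ 0\ .
$$
Moreover $w(\nu)\le Sp^{(m-1)r}<p^{mr}$. So $\pi_b(z)$ has a well defined class modulo $I^{w(\nu)+1}$, and only the terms of type $\nu$ contribute to it. This class is
$$
\sum_{\alpha\text{ of type }\nu}\lambda_\alpha\prod_j\big(\ell_j^{\alpha_j}\big)^{p^{jr}}\ \in\ I^{w(\nu)}/I^{w(\nu)+1}\ .
$$
It is non-zero by Lemma \ref{digits}, since $\nu_j\le S<p^r$.
\end{proof}

\subsection{From elements to matrices}
For $b\in\fm$ we denote by $\ev_b$ the substitution $\varepsilon\mapsto b$, on groups and on completed group algebras.

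\begin{proposition}\label{local}
Let $B$ be a matrix over $k[[U_\infty]]$. For all large $r$ and all $b\in p^r\cO^\times$ we have $\rk_U(\ev_b(B))=\rk_{U_\infty}(B)$.
\end{proposition}

\begin{proof}
The inequality $\le$ is Lemma \ref{mono} (i). Let $B_m$ be the image of $B$ over $k[[U_m]]$. The numbers $\rk_{U_m}(B_m)$ are bounded, and are integers by Lemma \ref{harris}. By Lemma \ref{mono} (ii), we can therefore fix $m$ such that
$$
s:=\rk_{U_\infty}(B)=\rk_{U_m}(B_m)\ .
$$
We may suppose $s>0$. Choose an $s\times s$ submatrix $C$ of $B$ whose image $C_m$ is invertible over $Q(U_m)$. Clearing denominators gives a matrix $P$ over $k[[U_m]]$ and a non-zero $z\in k[[U_m]]$ with $PC_m=z\cdot1_s$.

Let $b$ be as in Proposition \ref{kron} for this $z$. Lift $\pi_b(P)$ and $\pi_b(z)$ to $\tilde P$ and $\tilde z$ over $k[[U]]$. Then $v(\tilde z)<p^{mr}$. The matrix $\ev_b(C)$ lifts $\pi_b(C_m)$, so
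$$
\tilde P\,\ev_b(C)=\tilde z\cdot1_s+Y\ ,\qquad\text{where $Y$ has entries in } I^{p^{mr}}\ .
$$
Let $x\in k[[U]]^s$ be a non-zero column, and let $v(x)$ be the least order of its entries. We have
$$
v(\tilde zx)=v(\tilde z)+v(x)<p^{mr}+v(x)\le v(Yx)\ .
$$
Hence $\ev_b(C)x\ne0$. Any column over $Q(U)$ has a common right denominator, so $\ev_b(C)$ is invertible over $Q(U)$. Lemma \ref{harris} now gives $\rk_U(\ev_b(B))\ge s$.
\end{proof}

\section{Families of representations}\label{S4}

\subsection{Finiteness of the exceptional set}
Put $\mathcal G=GL_N(\cO[[T]])$. This is a virtually pro-$p$ group. Theorem \ref{A} is the following statement applied to the matrix $\rho(A)$.

\begin{theorem}\label{universal}
Let $A$ be a matrix over $k[[\mathcal G]]$, and let $A(a)$ be its image under $T\mapsto a$. Then $\rk_{GL_N(\cO)}(A(a))\le\rk_{\mathcal G}(A)$ for all $a\in\fm$, with equality for all but finitely many $a$.
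\end{theorem}

\begin{proof}
The kernel of $T\mapsto a$ on $\mathcal G$ is pro-$p$, which gives the inequality. As $\fm$ is compact, it remains to prove equality on a punctured neighbourhood of each $a_0\in\fm$.

Let $e$ be the ramification index of $\cO$. An element $a\ne a_0$ close to $a_0$ has the form
$$
a=a_0+q\varpi^cb\ ,\qquad 0\le c<e\ ,\quad b\in p^r\cO^\times\ ,
$$
with $r$ large. So we may fix $c$. The substitution $\sigma:T\mapsto a_0+q\varpi^c\varepsilon$ is a continuous injection $\cO[[T]]\to\cO[[\varepsilon]]$. It embeds $\mathcal G$ in the closed subgroup
$$
H=\{g\in GL_N(\cO[[\varepsilon]])\ :\ g \text{ is constant modulo } q\}\ .
$$
The group $U_\infty$ is open and normal in $H$, and
$$
H/U_\infty=GL_N(\cO/q\cO)=GL_N(\cO)/U\ .
$$
Let $\iota$ be the order of this group. We choose representatives for it in $GL_N(\cO)$, and use them to form the matrices of Lemma \ref{mono} (iii) for both $H$ and $GL_N(\cO)$.

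Put $B=\sigma(A)^\flat$. The map $\ev_b$ fixes the representatives and sends $\sigma(A)$ to $A(a)$. Hence $\ev_b(B)=A(a)^\flat$. For large $r$, Lemma \ref{mono} and Proposition \ref{local} give
$$
\iota\,\rk_{GL_N(\cO)}(A(a))=\rk_U(\ev_b(B))=\rk_{U_\infty}(B)=\iota\,\rk_H(\sigma(A))=\iota\,\rk_{\mathcal G}(A)\ .
$$
\end{proof}

\begin{remark}\label{enlarge}{\rm
By Lemma \ref{mono} (i), the number $\rk_\rho(A)$ does not change when $\cO$ is enlarged. It therefore bounds $\rk_{\rho_a}(A)$ for every $a\in\overline{\mathbb Q}_p$ with $|a|<1$. The finiteness assertion does require a fixed $\cO$. For example, let $\Gamma=\langle\gamma\rangle$, $\rho(\gamma)=1+T$ and $A=\gamma-1$. The rank drops whenever $1+a$ is a root of unity.}
\end{remark}

\subsection{Families through the trivial representation}
The group algebra of a finitely generated torsion-free nilpotent group is a noetherian domain, so it has an Ore skew field of fractions. We use the following special case of a theorem of Jaikin-Zapirain (\cite{J3} Thm.\ 1.2; see also \cite{BLLS} \S4).

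\begin{theorem}[Jaikin-Zapirain]\label{JZ}
Let $\Gamma$ be finitely generated, and let $(\Gamma^{(m)})$ be a descending chain of normal subgroups with trivial intersection and torsion-free nilpotent quotients. For a matrix $A$ over $k[\Gamma]$, the rank of $A$ over the skew field of fractions of $k[\Gamma/\Gamma^{(m)}]$ tends to $\rk_{\mathcal D}(A)$.
\end{theorem}

\begin{theorem}\label{through}
Let $\Gamma$ be finitely generated, and let $\rho:\Gamma\to GL_N(\cO[[T]])$ be injective with $\rho_0$ trivial. Then $\Gamma$ is residually torsion-free nilpotent, and:

(i) For each matrix $A$ over $k[\Gamma]$, we have $\rk_{\rho_a}(A)=\rk_{\mathcal D}(A)$ for all but finitely many $a\in\fm$.

(ii) The member $\rho_a$ is approximating for all but countably many $a\in\fm$.
\end{theorem}

\begin{proof}
(i) Let $\rho^{(m)}$ be the reduction of $\rho$ modulo $T^m$, and let $\Gamma^{(m)}$ be its kernel. These kernels have trivial intersection. The homomorphism $\rho^{(m)}$ takes values in $1+TM_N(\cO[T]/T^m)$. This group is torsion-free nilpotent, and $T\mapsto q\varepsilon$ embeds it in $U_m$.

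The resulting map $k[\Gamma/\Gamma^{(m)}]\to k[[U_m]]$ is injective, since finitely many distinct elements of $U_m$ remain distinct in a finite quotient. It extends to an embedding of the skew fields of fractions. By Lemmas \ref{mono} (i) and \ref{harris}, the rank in Theorem \ref{JZ} is thus $\rk_{\rho^{(m)}}(A)$.

By Lemma \ref{mono}, these numbers increase to $\rk_\rho(A)$. Hence $\rk_\rho(A)=\rk_{\mathcal D}(A)$, and Theorem \ref{A} applies.

(ii) The numbers $\rk_{\rho_a}(A)$ and $\rk_\rho(A)$ do not change under an extension of $k$. Every matrix is defined over a finitely generated field. Up to isomorphism there are countably many pairs consisting of such a field $k_0$ and a matrix over $k_0[\Gamma]$. Outside the union of the corresponding finite sets, we have $\rk_{\rho_a}=\rk_\rho=\rk_{\mathcal D}$ over every $k$.
\end{proof}

\section{Free groups}\label{S5}

{\sl Let $F$ be free on $x_1,\dots,x_d$. Let $G$ be a uniform pro-$p$ group with $\Zp$-Lie algebra $L$, and suppose that $\Qp\otimes L$ is not soluble. We take $\cO=\Zp[\varpi]$ with $\varpi^2=p$.}

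\subsection{Proof of the main theorem}
The map $\exp:L\to G$ is a homeomorphism which preserves Haar measure. Moreover $[L,L]\subset qL$ and $\Ad(\exp X)=\exp(\ad X)$ (\cite{DDMS} Chapters 4 and 9). For $X=(X_1,\dots,X_d)\in L^d$ we define $\phi_X:F\to G$ by $\phi_X(x_i)=\exp X_i$.

\begin{lemma}\label{faithful}
The set $\Omega$ of $X\in L^d$ for which $\Ad\circ\phi_X$ is injective has full measure.
\end{lemma}

\begin{proof}
The linear group $\Ad(G)$ is not virtually soluble, because its Lie algebra is the quotient of $\Qp\otimes L$ by the centre. By the Tits alternative \cite{Ti} it contains a free group of rank $d$. So for $w\ne1$ in $F$ the function $X\mapsto\Ad(\phi_X(w))-1$ is not identically zero. Its entries are power series in the coordinates of $X$ which converge on $L^d$. Its zero set therefore has measure zero, and there are countably many $w$.
\end{proof}

\begin{lemma}\label{line}
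Let $A$ be a matrix over $k[F]$. We have $\rk_{\phi_X}(A)\le\rk_{\mathcal D}(A)$ for all $X\in L^d$. If $X\in\Omega$, then $\rk_{\phi_{tX}}(A)=\rk_{\mathcal D}(A)$ for all but finitely many $t\in\Zp$.
\end{lemma}

\begin{proof}
By Lemma \ref{harris}, $\rk_{\phi_X}(A)$ is the rank of the image of $A$ over a skew field. The rank over the free field is the largest such rank (\cite{Co} Chapter 7). This gives the inequality.

Let $N$ be the rank of $L$. We define a family by
$$
\rho(x_i)=\exp\big(T\varpi^{-1}\ad X_i\big)\ .
$$
Normalize the $p$-adic valuation by $v_p(p)=1$. For $n\ge1$, the coefficient of $T^n$ has valuation at least
$$
n\Big(v_p(q)-\frac12\Big)-\frac{n-1}{p-1}\ \ge\ 0\ .
$$
So $\rho$ takes values in $GL_N(\cO[[T]])$, and $\rho_0$ is trivial. For $t\in\Zp$ we have $\rho_{\varpi t}=\Ad\circ\phi_{tX}$. If $X\in\Omega$, the case $t=1$ shows that $\rho$ is injective. By Theorem \ref{through} and Lemma \ref{mono} (i), for all but finitely many $t$,
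$$
\rk_{\mathcal D}(A)=\rk_{\Ad\circ\phi_{tX}}(A)\le\rk_{\phi_{tX}}(A)\ .
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(i) By Lemma \ref{line} the set in question corresponds to
$$
Z_A=\{X\in L^d\ :\ \rk_{\phi_X}(A)<\rk_{\mathcal D}(A)\}\ .
$$
The function $X\mapsto\rk_{\phi_X}(A)$ takes integer values and is a supremum of locally constant functions. Hence $Z_A$ is closed. Multiplication by $t\in\Zp^\times$ preserves the measure of $L^d$. Giving $\Zp^\times$ total mass $1$, we obtain from Fubini's theorem
$$
\operatorname{vol}(Z_A)=\int_{L^d}\operatorname{vol}\{t\in\Zp^\times:tX\in Z_A\}\,dX\ .
$$
The integrand vanishes on $\Omega$ by Lemma \ref{line}, so the integral is zero by Lemma \ref{faithful}.

(ii) A closed set of measure zero is nowhere dense. By (i), $\rk_{\mathcal D}(A)$ is the maximum of the numbers $\rk_{\phi_X}(A)$, so $Z_A$ does not change under an extension of $k$. As in the proof of Theorem \ref{through} (ii), there are only countably many distinct sets $Z_A$. Their union is meagre and has measure zero.

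Let $\phi$ be approximating. The free field and the skew field generated by $\phi(k[F])$ in $Q(G)$ are both generated by $k[F]$, and the same square matrices over $k[F]$ become invertible over them. By Cohn's classification (\cite{Co} Chapter 7) they are isomorphic over $k[F]$.
\end{proof}

\subsection{Surface groups}
The construction below is the usual one by twisting along a curve (\cite{Bau}, \cite{BGSS}).

\begin{corollary}
The fundamental group of a closed orientable surface of genus at least $2$ has an approximating homomorphism to $G=\ker(SL_2(\Zp)\to SL_2(\mathbb Z/q\mathbb Z))$.
\end{corollary}

\begin{proof}
Take $d=2$, $L=q\,\mathfrak{sl}_2(\Zp)$ and $X\in\Omega$. As in Lemma \ref{line}, the formula $\rho(x_i)=\exp(T\varpi^{-1}X_i)$ defines an injective family $F\to SL_2(\cO[[T]])$, with $\rho_0$ trivial and $\rho_{\varpi t}=\phi_{tX}$.

Put $w=[x_1,x_2]$ and $\Gamma=\langle F,z\mid zw=wz\rangle$. The subgroup generated by $F$ and $zFz^{-1}$ is the surface group of genus $2$, which contains those of higher genus. For $\tau\in\Zp$ we extend $\rho$ to a family $\rho^\tau$ of representations of $\Gamma$ by
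$$
\rho^\tau(z)=\rho(w)^\tau=\sum_{n\geq 0}\binom\tau n(\rho(w)-1)^n\ .
$$
Let $\gamma\ne1$ in $\Gamma$. By Baumslag's lemma \cite{Bau}, the retraction $\Gamma\to F$ with $z\mapsto w^n$ does not kill $\gamma$ when $n$ is large. The coefficients of the powers of $T$ in $\rho^\tau(\gamma)-1$ are polynomials in $\tau$, and so they are not all zero. Hence $\rho^\tau$ is injective for all but countably many $\tau$.

Fix such a $\tau$. The members $\rho^\tau_{\varpi t}$, for $t\in\Zp$, take values in $G$. We apply Theorem \ref{through} (ii) to the restriction of $\rho^\tau$ to the surface group.
\end{proof}

\section{Betti numbers and class groups}\label{S6}

{\sl In this section $\cO$ is arbitrary. For $\theta:\Gamma\to GL_N(\cO)$ we use the tower formed by the kernels of $\theta$ modulo $p^n$. We denote by $d(\theta)$ the dimension of the closure of $\theta(\Gamma)$.}

\subsection{Covering spaces}
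Let $(C_j,\partial_j)$ be a complex of free $\Fp[\Gamma]$-modules of finite ranks $c_j$. For a profinite $\Gamma$ we take free $\Fp[[\Gamma]]$-modules and continuous representations. Put
$$
\beta_j(\theta)=c_j-\rk_\theta(\partial_j)-\rk_\theta(\partial_{j+1})\ .
$$
This is the limit of the $j$-th Betti numbers in the tower, divided by the index. When $d(\theta)>0$, Harris's theorem (\cite{BLLS} Thm.\ 2.1) shows that the Betti number at a level of index $D$ is
\begin{equation}\label{error}
\beta_j(\theta)D+O\big(D^{1-1/d(\theta)}\big)\ .
\end{equation}
Theorem \ref{A} and Remark \ref{enlarge} give at once:

\begin{corollary}\label{betti}
Let $\rho$ be a family of representations of $\Gamma$, and let $a_0\in\overline{\mathbb Q}_p$ with $|a_0|<1$. For each $j$ we have $\beta_j(\rho_a)=\beta_j(\rho)\le\beta_j(\rho_{a_0})$ for all but finitely many $a\in\fm$.
\end{corollary}

So a bound for one reducible member gives a bound for almost all the others.

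\begin{corollary}\label{knot}
Let $M$ be the exterior of a knot in $S^3$, and let $\rho$ be a family of representations of $\pi_1(M)$. Suppose that the semisimplification of some member $\rho_{a_0}$ has infinite abelian image. Then, for all but finitely many $a\in\fm$, the covers $M_n$ in the tower of $\rho_a$ satisfy
$$
\dim H_1(M_n,\Fp)=o\big([M_n:M]\big)\ .
$$
\end{corollary}

\begin{proof}
Let $\theta$ be the semisimplification of $\rho_{a_0}$. Since $H_1(M,\mathbb Z)=\mathbb Z$, the tower of $\theta$ consists of cyclic covers, and their degrees are unbounded. The infinite cyclic cover has finite dimensional homology over $\Fp$ \cite{Mi}. By the Wang sequence the finite cyclic covers have bounded $\Fp$-Betti numbers, so $\beta_1(\theta)=0$.

The closure of the image of $\rho_{a_0}$ maps onto that of $\theta$. The kernel consists of unipotent matrices, hence is pro-$p$. Lemma \ref{mono} (i) gives $\beta_1(\rho_{a_0})=0$, and Corollary \ref{betti} applies.
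\end{proof}

\begin{remark}{\rm
For the figure-eight knot, Riley \cite{Ri} showed that the two standard meridians can be sent to
$$
\begin{pmatrix}s&1\\0&s^{-1}\end{pmatrix}\ ,\quad\begin{pmatrix}s&0\\-T&s^{-1}\end{pmatrix}\qquad\text{whenever}\qquad s^2+s^{-2}=3+\frac{T^2}{1+T}\ .
$$
Let $p\ne2,5$, and let $\cO$ be the ring of integers of $\Qp(\sqrt5)$. Hensel's lemma gives a solution $s\in\cO[[T]]^\times$, and Corollary \ref{knot} applies with $a_0=0$. The curve above is irreducible and contains the holonomy representation. So $\rho_a$ is injective when $a$ is transcendental over $\mathbb Q$.}
\end{remark}

\subsection{Class groups}
{\sl Let $p$ be odd and put $K=\mathbb Q(\mu_p)$. Let $\Gamma$ be the Galois group of the maximal pro-$p$ extension of $K$ which is unramified outside $p$.}

\bigskip
In a $p$-adic Lie extension, the vanishing of Iwasawa's $\mu$-invariant corresponds to sublinear growth of the $p$-rank of the class group (see \cite{HM}). The next result carries the Ferrero--Washington theorem to extensions which need not contain any $\Zp$-extension.

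\begin{corollary}\label{class}
Let $\rho$ be a continuous family of representations of $\Gamma$. Suppose that, for some $a_0\in\overline{\mathbb Q}_p$ with $|a_0|<1$, the fixed field of $\ker\rho_{a_0}$ contains $\mathbb Q(\mu_{p^\infty})$. Then, for all but finitely many $a\in\fm$, we have $d(\rho_a)>0$, and the fields $K_n$ in the tower of $\rho_a$ satisfy
$$
\dim_{\Fp}\Cl(K_n)/p=O\big([K_n:K]^{1-1/d(\rho_a)}\big)\ .
$$
\end{corollary}

\begin{proof}
The pro-$p$ group $\Gamma$ is finitely presented, because $H^1(\Gamma,\Fp)$ and $H^2(\Gamma,\Fp)$ are finite. We use the terms of degree $\le2$ of a minimal free resolution of $\Fp$ over $\Fp[[\Gamma]]$.

Let $W\subset\Gamma$ be open and normal, with fixed field $K'$. Let $s(K')$ be the number of primes of $K'$ above $p$, and let $\Cl'(K')$ be the quotient of $\Cl(K')$ by their classes. Kummer theory and the unit theorem give
$$
\delta(K'):=\dim H_1(W,\Fp)-\frac{p-1}2\,[\Gamma:W]=s(K')+\dim\Cl'(K')/p\ .
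$$
In particular $\delta(K')\ge1$ and $\delta(K')\ge\dim\Cl(K')/p$.

In the cyclotomic tower $s(K')=1$, and $\delta(K')$ is bounded by the Ferrero--Washington theorem \cite{FW}. So $\beta_1=(p-1)/2$ for that tower. By Lemma \ref{mono} (i) and Corollary \ref{betti}, for all but finitely many $a$,
$$
\beta_1(\rho_a)\le\beta_1(\rho_{a_0})\le\frac{p-1}2\ .
$$
For these $a$ the ratio $\delta(K_n)/[K_n:K]$ tends to $0$. As $\delta(K_n)\ge1$, the tower is infinite, and \eqref{error} gives the stated bound.
\end{proof}

\begin{remark}{\rm
Take $p=691$. The Hida family through the cusp form $\Delta$ has coefficients in $\Zp[[T]]$, since the space of cusp forms of weight $12$ and level one has dimension one. Its Galois representation \cite{Hi} preserves a reflexive, hence free, lattice. The residual semisimplification is $1\oplus\omega^{11}$, where $\omega$ is the Teichm\"uller character, so the restriction to $K$ factors through $\Gamma$. Let $\rho$ be its adjoint.

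As $691$ divides the numerator of $B_{12}$, the Iwasawa power series of $L_p(s,\omega^{12})$ has a zero. At this zero the family meets the Eisenstein family (\cite{Wi} \S4), so its semisimplification is $1\oplus\chi$ for an odd character $\chi$ of $\operatorname{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)$. This character has infinite order, since $B_{1,\chi}\neq0$ for odd $\chi$ of finite order. Hence Corollary \ref{class} applies to $\rho$.

At a level one eigenform in the family the projective image is open in $PGL_2(\Zp)$ \cite{Rib}. Thus, for all but finitely many positive weights congruent to $12$ modulo $690$, the corresponding tower has degrees of order $p^{3n}$ and class groups of $p$-rank $O(p^{2n})$.}
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ar} K. Ardakov, Prime ideals in nilpotent Iwasawa algebras, Invent. Math. 190 (2012).
\bibitem{Bab} V. A. Baba\u{\i}cev, On the linear nature of the behaviour of Iwasawa's $\mu$-invariant, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).
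\bibitem{Bau} G. Baumslag, On generalised free products, Math. Z. 78 (1962).
\bibitem{BLLS} N. Bergeron, P. Linnell, W. L\"uck, R. Sauer, On the growth of Betti numbers in $p$-adic analytic towers, Groups Geom. Dyn. 8 (2014); arXiv:1204.3298.
\bibitem{BGSS} E. Breuillard, T. Gelander, J. Souto, P. Storm, Dense embeddings of surface groups, Geom. Topol. 10 (2006).
\bibitem{CE} F. Calegari, M. Emerton, Mod-$p$ cohomology growth in $p$-adic analytic towers of $3$-manifolds, Groups Geom. Dyn. 5 (2011).
\bibitem{Ch} C.-L. Chai, A rigidity result for $p$-divisible formal groups, Asian J. Math. 12 (2008).
\bibitem{Co} P. M. Cohn, Free ideal rings and localization in general rings, Cambridge University Press, 2006.
\bibitem{DDMS} J. D. Dixon, M. du Sautoy, A. Mann, D. Segal, Analytic pro-$p$ groups, second edition, Cambridge University Press, 1999.
\bibitem{FW} B. Ferrero, L. Washington, The Iwasawa invariant $\mu_p$ vanishes for abelian number fields, Ann. of Math. 109 (1979).
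\bibitem{FHL} S. P. Fisher, S. Hughes, I. J. Leary, Homological growth of Artin kernels in positive characteristic, arXiv:2212.03187.
\bibitem{Gr} R. Greenberg, The Iwasawa invariants of $\Gamma$-extensions of a fixed number field, Amer. J. Math. 95 (1973).
\bibitem{HM} F. Hajir, C. Maire, Prime decomposition and the Iwasawa mu-invariant, arXiv:1601.04195.
\bibitem{Ha} M. Harris, $p$-adic representations arising from descent on abelian varieties, Compositio Math. 39 (1979); correction, ibid. 121 (2000).
\bibitem{Hi} H. Hida, Galois representations into $GL_2(\Zp[[X]])$ attached to ordinary cusp forms, Invent. Math. 85 (1986).
\bibitem{J1} A. Jaikin-Zapirain, $L^2$-Betti numbers and their analogues in positive characteristic, in: Groups St Andrews 2017 in Birmingham, Cambridge University Press, 2019.
\bibitem{J2} A. Jaikin-Zapirain, The base change in the Atiyah and the L\"uck approximation conjectures, Geom. Funct. Anal. 29 (2019).
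\bibitem{J3} A. Jaikin-Zapirain, The universality of Hughes-free division rings, Selecta Math. 27 (2021).
\bibitem{JS} A. Jaikin-Zapirain, H. Souza, Sylvester domains and pro-$p$ groups, arXiv:2402.14130.
\bibitem{Le} J. Lewin, Fields of fractions for group algebras of free groups, Trans. Amer. Math. Soc. 192 (1974).
\bibitem{LLS} P. Linnell, W. L\"uck, R. Sauer, The limit of $\Fp$-Betti numbers of a tower of finite covers with amenable fundamental groups, Proc. Amer. Math. Soc. 139 (2011).
\bibitem{Lu} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, Geom. Funct. Anal. 4 (1994).
\bibitem{Mi} J. Milnor, Infinite cyclic coverings, in: Conference on the Topology of Manifolds, Prindle, Weber and Schmidt, 1968.
\bibitem{Mo} P. Monsky, Some invariants of $\Zp^d$-extensions, Math. Ann. 255 (1981).
\bibitem{Rib} K. Ribet, On $\ell$-adic representations attached to modular forms, Invent. Math. 28 (1975).
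\bibitem{Ri} R. Riley, Nonabelian representations of $2$-bridge knot groups, Quart. J. Math. Oxford 35 (1984).
\bibitem{Ti} J. Tits, Free subgroups in linear groups, J. Algebra 20 (1972).
\bibitem{Wi} A. Wiles, The Iwasawa conjecture for totally real fields, Ann. of Math. 131 (1990).
\end{thebibliography}

\end{document}
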